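\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\tr}{^{\top}}

\begin{document}

\title[A Roy model with many sectors]{Monotonicity, identification and testability \\ of a Roy model with many sectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study self-selection among $K$ unordered sectors, when instruments are continuous and nothing is known about which sectors they favor. We call selection {\em monotone} if no change in the instruments creates a cycle of flows between sectors. We first extend Vytlacil's equivalence theorem. With four or more sectors and a support condition on heterogeneity, the absence of two-way flows implies that choices maximize additively separable utilities. This holds locally when the instruments move sector shares in all directions, and globally when they attain all interior shares. With three sectors the statement is false, and we supply the missing condition. We then show that monotonicity point identifies the flows and the marginal treatment effects between pairs of sectors, from $K-1$ instruments and a baseline covariate with as few as three values, under a rank condition on observables. This requires no utility model, no sector specific exclusion, no data on second choices and no large support. Finally, we derive sharp testable implications of Roy selection on expected earnings, with unknown costs and unknown information.
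\end{abstract}

\maketitle

{\scriptsize \textbf{Keywords}: Roy model, monotonicity, unordered treatments, additive separability, marginal treatment effects, testability, college major.

\textbf{JEL subject classification}: C14, C26, C35, I21, J24}

\section*{Introduction}

Roy \cite{Roy} described a village whose inhabitants either hunt or fish, and self-selection is still best understood in that two-sector economy. Three results organize the theory. The monotonicity condition of Imbens and Angrist \cite{IA} is equivalent to a generalized Roy model, in which choices maximize the sum of an index of the instruments and an unobserved term (Vytlacil \cite{Vyt}). Under monotonicity, any continuous instrument identifies the effect of the sector on individuals at the margin of choice (Heckman and Vytlacil \cite{HV}). And Roy's own hypothesis, that people go where they expect to earn most, can be confronted with data, as in \cite{DM,EHV,MHM,HMM}.

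The choices to which the model is applied seldom have two alternatives. Mourifi\'e, Henry and M\'eango \cite{MHM} group university majors into STEM and non-STEM fields, and reject selection on earnings for several groups of graduates. They point to a generalized Roy model as the next step, and note an obstacle to it: majors do not differ in cost in any clear way. The available shifters of choice act on all fields at once, in unknown proportions. Grouping fields is not harmless either, since instruments also move people within groups \cite{NOS}.

With three or more unordered sectors, existing results rely on more structure. Heckman and Pinto \cite{HP} characterize {\em unordered monotonicity}, which forbids a sector to gain some people while it loses others. Generalized Roy models with rich instruments violate that condition. They do rule out two-way flows between any two sectors \cite{LS20}, a restriction that Navjeevan and Pinto \cite{NP} study as minimal monotonicity. We know of no converse for general instruments. As for identification, \cite{HUV} and \cite{Mountjoy} use instruments that target particular sectors, \cite{KLM} use data on next-best alternatives, and \cite{BHT} test designs in which each instrument value encourages at most one choice. Lee and Salani\'e \cite{LS18} identify marginal effects once the thresholds that govern selection are known, and observe that identifying the thresholds is model specific; see also \cite{Tsuda}.

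The object of this article is to extend the three results above to any number of sectors, without assuming that any instrument targets any sector. We use one behavioral restriction: when the instruments change, the sectors can be ranked so that everyone who switches moves up. The ranking is unknown, and may depend on the change.

Our first result is a representation theorem. With at least four sectors, and under support conditions, the absence of two-way flows forces choices to maximize additively separable utilities. Utility maximization is part of the conclusion. The case of three sectors is exceptional: the equivalence fails there, and one further condition restores it.

Our second result concerns identification. Monotonicity implies that, after an unknown linear change of instruments, the response of sector shares is a symmetric matrix in every subpopulation. Three subpopulations generically determine that change of instruments, for any number of sectors. The data thus reveal, for each sector, the combination of instruments that acts as a subsidy to that sector alone. Marginal effects between pairs of sectors are then differences of Wald ratios. Without the covariate, even their signs can be unidentified.

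Our third result returns to Roy's hypothesis. We give conditions on identified quantities that are necessary and sufficient for selection on expected earnings net of unknown costs, whatever individuals know. We do the same for perfect foresight, under which the joint distribution of all potential outcomes is identified.

Several ingredients come from elsewhere. Symmetry of cross-derivatives is used for identification, with alternative specific regressors, in \cite{AR}. Covariates are used to recover utility indices in additive or index models in \cite{BH,HOSSD,KZ}. We derive the symmetry from monotonicity alone. The representation theorem rests on the separability theorems of Debreu \cite{D60} and Gorman \cite{Gorman}, and on a theorem of Saks and Yu \cite{SY} from mechanism design. The key lemma for identification adapts the chordless cycle argument of Camion \cite{Camion}, and is related to results of Lucas \cite{Lucas} on weak maps of matroids. Throughout, instruments are exogenous and continuous. We do not treat the stochastically monotone instruments of \cite{MHM}, nor estimation.

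\subsection*{Outline} Section~\ref{sec:frame} sets out the framework. Section~\ref{sec:rep} relates monotonicity to the generalized Roy model. Section~\ref{sec:id} identifies flows and marginal effects. Section~\ref{sec:test} concerns the testability of Roy selection. Section~\ref{sec:conc} concludes, and the appendix contains the proofs.

\section{Analytical framework}\label{sec:frame}

There are $K=n+1\geq3$ sectors, labeled $0,\dots,n$. An individual has a potential outcome $Y_k$ in each sector, and a potential choice $D(z)$ at each value $z\in\cZ$ of the instruments. The analyst observes the outcome $Y$, the sector $D$, the instruments $Z$, and a baseline covariate $W$. The latter takes finitely many values, each with positive probability. In the case of major choice, $W$ could record high school grades in three bands. Everything may be read conditionally on further covariates.

\begin{assumption}[Exogeneity]\label{ass:exo}
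For all $z$ and $w$, the distribution of $(Y,D)$ given $(Z,W)=(z,w)$ is the distribution of $(Y_{D(z)},D(z))$ given $W=w$.
\end{assumption}

Sector shares $p_k(z):=\PP(D(z)=k)$ are then identified. Let $S:=p(\cZ)$ be the set of share vectors that the instruments can attain, and let $\Delta^\circ$ be the set of all share vectors with positive entries. We call $S$ {\em open} if it is an open subset of $\Delta^\circ$. We write $H:=\{x\in\RR^K:\sum_kx_k=0\}$, $e_k$ for the $k$th unit vector, and $\mathbf 1$ for the vector of ones.

For $j\neq k$, we say that {\em there is a flow from $k$ to $j$ between $z$ and $z'$} if
\[
\PP(D(z)=k,\,D(z')=j)>0.
\]
Flows involve two potential choices, so they are not observed.

\begin{assumption}[Monotonicity]\label{ass:mon}
For every pair $(z,z')$, the flows between $z$ and $z'$ contain no cycle. Equivalently, the sectors can be ranked so that, almost surely, an individual who switches moves up.
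\end{assumption}

With two sectors, this is the condition of \cite{IA}. We say that there are {\em no two-way flows} if cycles of length two are ruled out. Assumption~\ref{ass:mon} applies to the whole population. The size of flows may therefore vary freely with $W$, but a flow cannot run in opposite directions in two groups.

\begin{definition}[Generalized Roy selection]\label{def:roy}
Selection is {\em generalized Roy} on $\cZ'\subseteq\cZ$ if there are an index $v:\cZ'\to\RR^K$ and a random vector $U\in\RR^K$ such that, for each $z\in\cZ'$, $D(z)$ is almost surely the unique maximizer of $k\mapsto v_k(z)+U_k$.
\end{definition}

The dependence between $U$, $W$ and potential outcomes is unrestricted. Under Definition~\ref{def:roy},
\begin{equation}\label{eq:up}
\text{a flow from $k$ to $j$ between $z$ and $z'$}\;\Rightarrow\;v_j(z')-v_k(z')>v_j(z)-v_k(z).
\end{equation}
Ranking sectors by $v_k(z')-v_k(z)$ shows that Assumption~\ref{ass:mon} holds.

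\section{Monotonicity and the generalized Roy model}\label{sec:rep}

\subsection{Heterogeneity}

We seek a converse to the last observation. It requires a population that is diverse enough.

\begin{assumption}[Rich heterogeneity]\label{ass:rich}
Whenever there is a flow from $k$ to $j$ between $z$ and $z'$, the following hold.
\begin{enumerate}
\item[(a)] For every $z''$, $\PP(D(z)=k,\,D(z')=j,\,D(z'')\in\{j,k\})>0$.
\item[(b)] For every third sector $l$, there is a flow between $z$ and $z'$ either from $k$ to $l$, or from $l$ to $j$.
\end{enumerate}
\end{assumption}

Part (a) says that some of the people who hesitate between two sectors have little taste for the others. Part (b) says that if $j$ gains ground on $k$, then $l$ gains on $k$ or loses to $j$, and that someone is close enough to the margin to respond. Both are vacuous with two sectors. Both hold in any random utility model with sector specific shocks of full support, whether or not it is separable or monotone (Appendix~\ref{app:add}).

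\subsection{Representation}

Suppose there are no two-way flows. By part (a), the flows from $k$ to $j$ order the instrument values. Each pair of sectors then has its own index $q_{jk}$, as in the two-sector theorem. Part (b) ties these indices together. For instance, $q_{20}$ is an increasing function of $q_{10}$ and $q_{21}$. With four sectors, $q_{30}$ can be computed in two ways, from $(q_{20},q_{32})$ or from $(q_{10},q_{31})$. The two computations can only agree if, after increasing transformations, the indices add up, that is, if $q_{jk}=v_j-v_k$. With three sectors there is no second computation, and we need the following condition.

\begin{assumption}[Cancellation, $K=3$]\label{ass:can}
There are no values $z_0,z_1,z_2,z_0',z_1',z_2'$ such that, for all $i$ and $k$ modulo $3$, there is a flow from $k$ to $k+1$ between $z_i$ and $z'_{i+k}$.
\end{assumption}

Generalized Roy selection satisfies Assumption~\ref{ass:can}, since the nine inequalities given by (\ref{eq:up}) would add up to $0>0$.

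\begin{theorem}[Representation of monotone selection]\label{thm:rep}
Suppose Assumption~\ref{ass:rich} holds, $S$ is open, and there are no two-way flows. If $K=3$, suppose also that Assumption~\ref{ass:can} holds.
\begin{enumerate}
\item Every point of $S$ has a neighborhood $N$ such that selection is generalized Roy on $p^{-1}(N)$.
\item If $S=\Delta^\circ$, selection is generalized Roy on $\cZ$.
\item In both cases, any other index has the form $\kappa v(z)+a+\gamma(z)\mathbf 1$, with $\kappa>0$, $a\in\RR^K$ and $\gamma$ real valued.
\end{enumerate}
\end{theorem}

No continuity is assumed, and $\cZ$ is an arbitrary set. The vector $U$ is constructed as a measurable function of countably many potential choices. Hence it inherits any independence from $Z$ that these choices have jointly with potential outcomes.

\begin{corollary}[Equivalence]
Let $K\geq4$ and $S=\Delta^\circ$. Under Assumption~\ref{ass:rich}, the absence of two-way flows, monotonicity, and generalized Roy selection on $\cZ$ are equivalent.
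\end{corollary}

The equivalence can be read in two ways. An analyst who accepts monotonicity loses nothing by writing an additive model. Conversely, monotonicity is as strong as additivity: people at the same margin must trade off the instruments at the same rate, a point made for two sectors in \cite{MTW}.

Neither the restriction on $K$ nor the condition on $S$ can be removed.

\begin{proposition}[Failure of the equivalence]\label{prop:three}
For every $K\geq3$, there are potential choices that satisfy Assumptions~\ref{ass:mon} and~\ref{ass:rich} and are not generalized Roy. For $K=3$, they can be chosen with $S=\Delta^\circ$, and so that Theorem~\ref{thm:rep}(1) fails.
\end{proposition}

\section{Identification of flows and marginal effects}\label{sec:id}

In this section we do not use Assumptions~\ref{ass:rich} and~\ref{ass:can}. The results therefore cover the models of Proposition~\ref{prop:three}, and models in which some pairs of sectors never exchange anyone.

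\subsection{Symmetry of responses}

Let $z$ be an interior point of $\cZ\subseteq\RR^n$. If there are more than $n$ instruments, hold the others fixed. Fix a function $g\geq0$ such that each $g(Y_k)$ is integrable. Indicator functions give distributions of outcomes, and positive and negative parts give means. An individual's net move from $k$ to $j$ is
\[
\xi_{jk}(h):=1\{D(z)=k,\,D(z+h)=j\}-1\{D(z)=j,\,D(z+h)=k\}.
\]

\begin{assumption}[Smoothness]\label{ass:smooth}
For all $j\neq k$ and all $w$, the functions $h\mapsto\EE[\xi_{jk}(h)\mid W=w]$ and $h\mapsto\EE[g(Y_j)\xi_{jk}(h)\mid W=w]$ are differentiable at $h=0$.
\end{assumption}

This is the analogue of the differentiability required by local instrumental variables. It implies the existence of the following row vectors, which are identified:
\begin{align*}
A_j(w)&:=\nabla_z\PP(D=j\mid Z=z,W=w),\\
A_j^g(w)&:=\nabla_z\EE[g(Y)1\{D=j\}\mid Z=z,W=w].
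\end{align*}
Let $A(w)$ be the $K\times n$ matrix with rows $A_j(w)$, and let $A:=\sum_w\PP(W=w)A(w)$. We view these matrices as maps from $\RR^n$ to $H$.

The difficulty is that $A(w)$ only records net changes in shares. It does not say who moves where. In a smooth generalized Roy model, however,
\begin{equation}\label{eq:fact}
A(w)=\Lambda(w)B,\qquad\Lambda(w)=\sum_{j<k}\lambda_{jk}(w)(e_j-e_k)(e_j-e_k)\tr,
\end{equation}
where $B$ is the Jacobian of $v$ and $\lambda_{jk}(w)$ is the density of people on the margin between $j$ and $k$ in group $w$. The matrix $\Lambda(w)$ is symmetric, because the people that a subsidy to $j$ draws from $k$ are those that a subsidy to $k$ draws from $j$. Hence $B\tr A(w)$ is symmetric for every $w$. This is a system of linear equations in $B$ with identified coefficients. The next condition ensures that it has one solution up to scale, and also that (\ref{eq:fact}) follows from monotonicity alone.

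\begin{assumption}[Rank]\label{ass:rank}
The map $A:\RR^n\to H$ is invertible, and the matrices $A^{-1}A(w)$ have no common invariant subspace other than $\{0\}$ and $\RR^n$.
\end{assumption}

Assumption~\ref{ass:rank} only involves the distribution of $(D,Z,W)$. It asks that substitution patterns differ across groups. Write $\Lambda$ for the average of the $\Lambda(w)$. In (\ref{eq:fact}), choose a basis of $H$ in which the quadratic form $\Lambda$ is the identity and $\Lambda(w_1)$ is diagonal. The condition holds if the diagonal entries are distinct and $\Lambda(w_2)$ has no zero entry. So, when $W$ has three or more values, it holds for Lebesgue almost all positive $(\lambda_{jk}(w))$, whatever the number of sectors. It fails when $W$ has only two values.

\subsection{Marginal effects between pairs of sectors}

\begin{theorem}[Identification under monotonicity]\label{thm:id}
Under Assumptions~\ref{ass:exo}, \ref{ass:mon}, \ref{ass:smooth} and~\ref{ass:rank}, the following hold.
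\begin{enumerate}
\item The linear maps $B:\RR^n\to H$ such that $B\tr A(w)$ is symmetric for all $w$ form a one-dimensional space. For exactly one of them, $B\tr A$ is positive definite with trace one. Call it $B$, and define $h^k\in\RR^n$ by $Bh^k=e_k-\mathbf 1/K$.
\item For $j\neq k$, the number $\lambda_{jk}(w):=-A_j(w)h^k$ is nonnegative and symmetric in $(j,k)$, and
\[
\PP(D(z)=k,\,D(z+h)=j\mid W=w)=\lambda_{jk}(w)\,\big[(Bh)_j-(Bh)_k\big]_++o(|h|).
\]
\item Suppose $\lambda_{jk}(w)>0$, and let
\begin{equation}\label{eq:wald}
M_{jk}(g):=\frac{A_j^g(w)\,h^k}{A_j(w)\,h^k}.
\end{equation}
For every $h$ with $(Bh)_j>(Bh)_k$, the means of $g(Y_j)$ and $g(Y_k)$ given
\[
\{D(z)=k,\;D(z+th)=j,\;W=w\}
\]
converge to $M_{jk}(g)$ and $M_{kj}(g)$ respectively, as $t\downarrow0$.
\end{enumerate}
\end{theorem}

The marginal treatment effect of sector $j$ relative to sector $k$ is thus $M_{jk}(g)-M_{kj}(g)$. To first order, moving the instruments in direction $h^k$ draws people into $k$ from the other sectors and causes no other switch. This is the sector specific variation that \cite{HUV} take as given, and (\ref{eq:wald}) is a local Wald ratio along it. Here the direction is computed from the data.

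Theorem~\ref{thm:id} also yields testable implications of monotonicity. The symmetry equations must have a solution with $B\tr A$ positive definite, and $A_j^g(w)h^k\leq0$ must hold for $j\neq k$ and all $g\geq0$ that satisfy Assumption~\ref{ass:smooth}. With three groups, there are $3n(n-1)/2$ symmetry equations for $n^2-1$ unknowns, so there are more equations than unknowns as soon as $K\geq4$.

The covariate cannot be dispensed with.

\begin{proposition}[Lack of identification without a covariate]\label{prop:non}
Let $K=3$ and let $W$ be constant. There are two models with binary outcomes that satisfy Assumptions~\ref{ass:exo}, \ref{ass:mon} and~\ref{ass:smooth}, have $A$ invertible, and imply the same distribution of $(Y,D)$ given $Z$, but in which the marginal effects of sector $0$ relative to sector $1$ have opposite signs.
\end{proposition}

\section{Testability of Roy selection}\label{sec:test}

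In the generalized Roy model, $U$ may reflect earnings, tastes, or social pressure. Roy's hypothesis is that it reflects earnings only. Since an exogenous instrument cannot move choices that depend on earnings alone, we allow for sector costs that depend on observables, as in \cite{DM}. We fix a group $W=w$ and work within it.

\begin{definition}[Roy selection]\label{def:earn}
There is {\em Roy selection with imperfect foresight} if there are a $\sigma$-algebra $\cI$ and a cost function $c:\cZ\to\RR^K$ such that, for each $z$, $D(z)$ is almost surely the unique maximizer of $k\mapsto\EE[Y_k\mid\cI]-c_k(z)$. Foresight is {\em perfect} if all $Y_k$ are $\cI$-measurable.
\end{definition}

Neither $\cI$ nor $c$ is known to the analyst. We test this hypothesis against the generalized Roy model, under a large support condition that we need for sharpness.

\begin{assumption}[Large support]\label{ass:large}
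The set $\cZ\subseteq\RR^n$ is open. Selection is generalized Roy on $\cZ$, where $v$ is a diffeomorphism onto $H$, and $U$ has support $H$ given $W=w$. At every $z$, Assumption~\ref{ass:rank} holds, all $\lambda_{jk}(w)$ are positive, and Assumption~\ref{ass:smooth} holds for the functions $y_+$, $y_-$, $1+\cos\omega y$ and $1+\sin\omega y$, $\omega\in\RR$.
\end{assumption}

The Jacobian of $v$ is then proportional to $B$ at each $z$, and this identifies $v$ up to location and one scale factor. We write $M_{jk}(z;g)$ for (\ref{eq:wald}) at $z$, extended linearly in $g$. Under Roy selection, someone who is indifferent between two sectors expects the same earnings net of costs in both. This suggests the conditions
\begin{align}
M_{jk}(z;y)-c_j(z)&=M_{kj}(z;y)-c_k(z),\label{eq:I}\\
e^{-i\omega c_j(z)}M_{jk}(z;e^{i\omega y})&=e^{-i\omega c_k(z)}M_{kj}(z;e^{i\omega y}),\label{eq:P}
\end{align}
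for all $z$, $\omega$ and $j\neq k$. The first equates mean net earnings on the two sides of each margin. The second equates their distributions.

\begin{theorem}[Sharp testable implications of Roy selection]\label{thm:test}
Under Assumptions~\ref{ass:exo} and~\ref{ass:large}, the index $v$ is identified up to $v\mapsto\kappa v+a$, $\kappa>0$, and the following hold.
\begin{enumerate}
\item There is Roy selection with imperfect foresight if and only if (\ref{eq:I}) holds with $c=a-\kappa v$, for some $\kappa>0$ and $a\in\RR^K$.
\item Perfect foresight implies (\ref{eq:P}) for a cost function of that form. Conversely, if (\ref{eq:P}) holds for such a function, potential outcomes can be redefined so that foresight is perfect, without changing choices or the distribution of observables.
\item Under perfect foresight, the joint distribution of $(Y_0,\dots,Y_n)$ is identified.
\end{enumerate}
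\end{theorem}

If (\ref{eq:I}) fails, no information structure reconciles choices with the maximization of expected net earnings. If (\ref{eq:I}) holds and (\ref{eq:P}) fails, choices are consistent with earnings maximization, but only under uncertainty. Condition (\ref{eq:I}) extends the equality of marginal benefits and costs in \cite{DM,EHV} to many sectors. Part (3) is the argument of Heckman and Honor\'e \cite{HH}, with recovered costs in the place of observed skill prices.

\section{Conclusion}\label{sec:conc}

The two-sector theory of selection extends to many unordered sectors, without instruments that target individual sectors. Under support conditions, monotonicity is equivalent to generalized Roy selection, except with three sectors, where a cancellation condition must be added. With a baseline covariate that changes substitution patterns, monotonicity identifies who moves where, and what the movers gain. These quantities decide whether choices can be explained by expected earnings. The price is one continuous exogenous instrument for each sector but one, and a direction of flows that is common to all covariate groups. What remains of these results with discrete or stochastically monotone instruments is left open.

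\begin{appendix}

\section{Proofs and additional results relating to the representation}

\subsection{Auxiliary results}

Besides invariance of domain, we use three published results.

\smallskip
\noindent\textbf{(R1)} (\cite{D64}). A complete and transitive ordering of a second countable topological space, whose strict upper and lower contour sets are open, is represented by a continuous real function.

\smallskip
\noindent\textbf{(R2)} (\cite{D60,Gorman}; see also \cite[Section~3.6]{KR} and \cite[Chapter~III]{Wakker}). Let $f$ be continuous and strictly increasing in each argument on a product of $n\geq2$ open intervals. If $n\geq3$, suppose that for each $i<n$, the ordering that $f$ induces on $(x_i,x_{i+1})$ does not depend on the other coordinates. If $n=2$, suppose the Thomsen condition:
\[
f(a_1,b_2)=f(a_2,b_1)\ \text{ and }\ f(a_1,b_3)=f(a_3,b_1)\quad\Rightarrow\quad f(a_2,b_3)=f(a_3,b_2).
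\]
Then $f$ induces the same ordering as $\sum_i\varphi_i(x_i)$, for some continuous and strictly increasing functions $\varphi_i$.

\smallskip
\noindent\textbf{(R3)} (\cite{SY}). Let $C\subseteq\RR^K$ be convex, and let $d:C\to\{0,\dots,n\}$ be such that $d(v)=k$ and $d(v')=j$ imply $v'_j-v'_k\geq v_j-v_k$. Then there are real numbers $u_k$, $k\in d(C)$, such that $d(v)$ maximizes $v_k+u_k$ over $k\in d(C)$, for every $v\in C$.

\begin{lemma}\label{lem:lip}
Under Assumption~\ref{ass:mon}, the following hold.
\begin{enumerate}
\item $\PP(D(z)\neq D(z'))\leq n\sum_k|p_k(z')-p_k(z)|$.
\item If $p_j(z')\leq p_j(z)$ for all $j\neq k$, there is no flow out of $k$ between $z$ and $z'$.
\end{enumerate}
\end{lemma}

\subsubsection*{Proof of Lemma~\ref{lem:lip}}
Give the sectors ranks $r_k\in\{0,\dots,n\}$ that increase along flows. Then
\[
\PP(D(z)\neq D(z'))\leq\EE[r_{D(z')}-r_{D(z)}]=\sum_kr_k\,(p_k(z')-p_k(z)),
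\]
which gives (1). If there is a flow out of $k$, follow flows until a sector $j\neq k$ with no outflow is reached. This sector has an inflow, so its share increases strictly. This gives (2).\qed

\subsection{Representation of monotone selection}

\subsubsection*{Proof of Theorem~\ref{thm:rep}}
\mbox{}

\emph{Step 1: an index for each pair of sectors.} Fix $(z,z')$. The relation ``there is a flow from $k$ to $j$'' on sectors is asymmetric, and it is negatively transitive by Assumption~\ref{ass:rich}(b). It is therefore a strict weak order, and Assumption~\ref{ass:mon} holds. By Lemma~\ref{lem:lip}(1), $D(z)=D(z')$ almost surely if $p(z)=p(z')$. We may therefore write $D(p)$ for $p\in S$, and $p\mapsto D(p)$ is continuous in probability.

Now fix $j\neq k$, and write $p'\succ p$ if there is a flow from $k$ to $j$ between $p$ and $p'$. This relation is asymmetric, since there are no two-way flows. If $p'\succ p$ and $p''\in S$, Assumption~\ref{ass:rich}(a) shows that a positive mass of the switchers choose $j$ at $p''$, or that a positive mass choose $k$. Hence $p''\succ p$ or $p'\succ p''$, and $\succ$ is a strict weak order on $S$. Its contour sets are open, by continuity in probability. By (R1), there are continuous functions $q_{jk}=-q_{kj}$ on $S$ such that there is a flow from $k$ to $j$ between $p$ and $p'$ if and only if $q_{jk}(p')>q_{jk}(p)$. Since flows weakly order the sectors, for each $(p,p')$ there are numbers $r_0,\dots,r_n$ such that
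\begin{equation}\label{eq:sign}
\operatorname{sign}\big(q_{jk}(p')-q_{jk}(p)\big)=\operatorname{sign}(r_j-r_k)\quad\text{for all }j\neq k.
\end{equation}

\emph{Step 2: additivity.} Let $x_i:=q_{i,i-1}$ for $i=1,\dots,n$. If $x(p)=x(p')$, all $r_k$ in (\ref{eq:sign}) are equal, so there is no flow and $p=p'$. Thus $x:S\to\RR^n$ is continuous and injective. By invariance of domain, it is a homeomorphism onto an open set. We use $x$ as coordinates. A {\em box} is a set $N=x^{-1}(I)$, where $I$ is a product of bounded open intervals whose closure lies in $x(S)$. Boxes cover $S$, and a nonempty intersection of two boxes is a box.

Let $f:=q_{n0}$ and $k<j$. Two facts follow from (\ref{eq:sign}).
\begin{enumerate}
\item[(i)] The index $q_{jk}$ depends on $x_{k+1},\dots,x_j$ only, and is strictly increasing in each.
\item[(ii)] If two points agree outside these coordinates, then $r_0=r_k$ and $r_j=r_n$, so $f$ and $q_{jk}$ rank the two points in the same way.
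\end{enumerate}
If $n\geq3$, facts (i) and (ii) with $(k,j)=(i-1,i+1)$ give the hypothesis of (R2) on any box.

If $n=2$, suppose the Thomsen condition fails on a box. After exchanging subscripts $2$ and $3$ if necessary, its two premises hold and $f(a_2,b_3)<f(a_3,b_2)$. Consider the points
\begin{gather*}
z_0=(a_2,b_1),\quad z_1=(a_3,b_2),\quad z_2=(a_1,b_3),\\
z'_0=(a_2,b_3),\quad z'_1=(a_3,b_1),\quad z'_2=(a_1,b_2).
\end{gather*}
For all $i$ modulo $3$, they satisfy
\[
x_1(z'_i)\geq x_1(z_i),\qquad x_2(z'_{i+1})\geq x_2(z_i),\qquad f(z'_{i+2})\leq f(z_i),
\]
and $f(z'_0)<f(z_1)$. Raise both coordinates of $z'_0$ and lower both coordinates of $z_1$ slightly. Then raise $x_1(z_0)$ and $x_2(z_2)$ by a much smaller amount. Finally, raise $x_1(z'_2)$ and $x_2(z'_1)$ by a still smaller amount. All nine inequalities are now strict, which contradicts Assumption~\ref{ass:can}. So the hypothesis of (R2) holds for $n=2$ as well.

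Given a box $N$, apply (R2) on a slightly larger box, and set $v_0:=0$ and $v_k:=\sum_{i\leq k}\varphi_i(x_i)$. Then $v$ is a homeomorphism of $N$ onto a bounded convex open subset $C$ of $\{v_0=0\}$. By (i), to compare two points of $N$ under $q_{jk}$, we may first make their coordinates other than $x_{k+1},\dots,x_j$ equal. Fact (ii) then gives, for $p,p'\in N$,
\begin{equation}\label{eq:iff}
\text{flow from $k$ to $j$ between $p$ and $p'$}\iff v_j(p')-v_k(p')>v_j(p)-v_k(p).
\end{equation}

\emph{Step 3: individual utilities.} On $N$, view $D$ as indexed by $v\in C$. Let $C_0$ be a countable dense subset of $C$. By (\ref{eq:iff}), for almost every individual, the map $v\mapsto D(v)$ satisfies the hypothesis of (R3) on $C_0$. Extend it to $C$ by assigning to $v\notin C_0$ any sector that is chosen at points of $C_0$ arbitrarily close to $v$. The inequalities in (R3) pass to the limit. Since $C$ is bounded, sectors that are never chosen can be given a low finite value of $u_k$. So the closed convex set
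\[
\{u\in\RR^K:\ v_{D(v)}+u_{D(v)}\geq v_j+u_j\text{ for all }v\in C_0\text{ and all }j\}
\]
is almost surely nonempty. Let $U^N$ be its element of smallest norm. It is measurable, as the limit of the smallest norm elements under finitely many of the constraints.

Any $v\in C$ is the limit of a sequence in $C_0$, along a subsequence of which choices converge almost surely to $D(v)$. Hence $D(v)$ maximizes $v_k+U^N_k$ almost surely. Suppose that, on an event of positive probability, $D(v)=k$ and some $j\neq k$ is also a maximizer. Let $v'$ equal $v+\varepsilon e_j$ up to a multiple of $\mathbf 1$. On that event, $D(v')=j$ almost surely, for every small $\varepsilon>0$. This contradicts continuity in probability. The maximizer is therefore unique, and (1) is proved.

\emph{Step 4: uniqueness.} Let $\tilde v$ be any function on $p^{-1}(N)$ that satisfies (\ref{eq:up}), normalized by $\tilde v_0=0$. By (\ref{eq:iff}), $\tilde v_j-\tilde v_k$ increases strictly whenever $v_j-v_k$ does. On the range of $v_j-v_k$, define
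\[
\psi_{jk}(s):=\inf\{\tilde v_j(z)-\tilde v_k(z):\ v_j(z)-v_k(z)>s\}.
\]
This function is nondecreasing and right-continuous. We have $\tilde v_j-\tilde v_k=\psi_{jk}(v_j-v_k)$ wherever $v_j-v_k$ is a continuity point of $\psi_{jk}$. For $1\leq i<n$, the pair $(s,t)=(v_i-v_{i-1},\,v_{i+1}-v_i)$ ranges over an open rectangle. The equation
\[
\psi_{i+1,i-1}(s+t)=\psi_{i,i-1}(s)+\psi_{i+1,i}(t)
\]
holds almost everywhere on it, hence everywhere by right-continuity. It follows that, for small $\delta$,
\[
\psi_{i,i-1}(s+\delta)-\psi_{i,i-1}(s)=\psi_{i+1,i}(t+\delta)-\psi_{i+1,i}(t).
\]
The common value depends on $\delta$ only, and is additive and monotone in $\delta$. So all the $\psi_{i,i-1}$ are affine with the same slope, and $\tilde v=\kappa v+a$ with $\kappa>0$. This proves (3) on a box. The global case of (3) will follow because $\Delta^\circ$ is connected.

\emph{Step 5: the global representation.} Let $S=\Delta^\circ$, and fix a countable cover by boxes. By Step 4, the indices of two overlapping boxes differ by a unique positive affine map. Since $S$ is simply connected, the monodromy principle allows us to renormalize the indices, and the $U^N$ with them, so that they agree on overlaps. This defines $v$ on $S$.

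Let $V^N(p):=\max_k(v_k(p)+U^N_k)$. On $N\cap N'$, both $V^N$ and $V^{N'}$ are piecewise affine functions of $v$. Almost surely, both have gradient $e_{D(p)}$ at each point $p$ of a countable dense set, so they differ by a constant. By monodromy again, there is a random function $V$ on $S$, zero at some fixed point, such that $V-V^N$ is constant on each $N$. Each $V(p)$ is measurable, since it is a finite sum of increments of the $V^N$.

Suppose $p'_j\leq p_j$ for all $j\neq k$. We claim that, almost surely,
\begin{equation}\label{eq:V}
V(p')-v_k(p')\leq V(p)-v_k(p),\quad\text{with equality on }\{D(p)=k\}.
\end{equation}
Divide the segment from $p$ to $p'$ into pieces, each contained in a box of the cover. By Lemma~\ref{lem:lip}(2), there is no flow out of $k$ between the ends of a piece. By (\ref{eq:iff}), no $v_j-v_k$ increases, so $V^N-v_k=\max_j(v_j-v_k+U^N_j)$ does not increase. On $\{D(p)=k\}$, sector $k$ is chosen at every division point, so $V^N-v_k=U^N_k$ at both ends of each piece. This proves (\ref{eq:V}).

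Let $p^m:=(1-1/m)e_k+\mathbf 1/(mK)$. The events $\{D(p^m)=k\}$ increase, up to null sets, and their probabilities tend to one. By (\ref{eq:V}), the sequence $V(p^m)-v_k(p^m)$ is almost surely eventually constant. Call its limit $U_k$. For any $p\in S$, (\ref{eq:V}) applies with $p'=p^m$ for all large $m$. Hence $V(p)\geq v_k(p)+U_k$, with equality on $\{D(p)=k\}$. As this holds for each $k$, $D(p)$ maximizes $v_k(p)+U_k$. Ties are excluded as in Step 3, and (2) follows.\qed

\subsection{Additional results}\label{app:add}

\subsubsection*{Assumption~\ref{ass:rich} in random utility models}
Let $D(z)$ maximize $u_k(z,\eta,\epsilon_k)$. Suppose each $u_k$ is continuous and strictly increasing in $\epsilon_k$ with range $\RR$, and $\epsilon$ has a positive density given $\eta$. Take an individual who switches from $k$ to $j$. Lowering the shocks of all other sectors gives (a). For (b), lower those shocks, and then set $\epsilon_l$ so that $u_j<u_l<u_k$ at $z$. If $u_l>u_k$ at $z'$, lowering $\epsilon_j$ produces a switch from $k$ to $l$. Otherwise $u_l<u_j$ at $z'$, and lowering $\epsilon_k$ produces a switch from $l$ to $j$. These switches are defined by strict inequalities, so they have positive probability given $\eta$.

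\subsubsection*{Proof of Proposition~\ref{prop:three}}
Let $K=3$, $\cZ=\RR^2$, $z=(x_1,x_2)$ and $t_i=\tanh x_i$. Define
\[
q_{10}:=x_1,\qquad q_{21}:=x_2,\qquad q_{20}:=f(x_1,x_2):=x_1+x_2+\tfrac14t_1t_2(t_1-t_2),
\]
and $q_{kj}:=-q_{jk}$. Both partial derivatives of $f$ lie in $[1/4,7/4]$. Hence (\ref{eq:sign}) holds for any two points, and any two of the three indices are coordinates on $\RR^2$. Moreover, $|q_{lk}-q_{lj}-q_{jk}|\leq1/2$.

Let $T$ be standard normal in $\RR^2$. Set $D(z)=j$ if $q_{jk}(z)>q_{jk}(T)$ for both $k\neq j$. By (\ref{eq:sign}), there is almost surely exactly one such $j$. A switch from $k$ to $j$ between $z$ and $z'$ requires $q_{jk}(z)<q_{jk}(T)<q_{jk}(z')$. Conversely, if $T$ satisfies these inequalities and $q_{lj}(T)$ is large enough, where $l$ is the third sector, the individual makes that switch and avoids $l$ at any given $z''$. So there is a flow from $k$ to $j$ exactly when $q_{jk}$ increases, and Assumptions~\ref{ass:mon} and~\ref{ass:rich} hold.

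The map $p$ is continuous with values in $\Delta^\circ$. It is injective by Lemma~\ref{lem:lip}(1), hence open. If $|z|\to\infty$, some $q_{jk}(z)$ tends to $-\infty$ along a subsequence, and then $p_j(z)\to0$. Thus $S$ is also closed in $\Delta^\circ$, and $S=\Delta^\circ$.

For distinct nonzero $s$ and $t$, we have $f(0,s)=f(s,0)$, $f(0,t)=f(t,0)$ and $f(s,t)\neq f(t,s)$. So the Thomsen condition fails in every neighborhood of the origin. By the perturbation in Step 2, so does Assumption~\ref{ass:can}. Selection is not generalized Roy on any such neighborhood.

For $K\geq4$, split sector $0$ into $K-2$ copies, and assign each individual to one copy by an independent lottery. Assumptions~\ref{ass:mon} and~\ref{ass:rich} still hold. The nine flows found above are still present, and they contradict (\ref{eq:up}).\qed

\section{Proofs and additional results relating to identification and testability}

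\subsection{Acyclic flows}

Let $E$ be a set of pairs of sectors, viewed as the edges of a graph. Orient each edge arbitrarily, and write $b_e:=e_j-e_k$ if $e$ points from $k$ to $j$. To each edge, attach a nonzero linear form $\ell_e$ on $\RR^n$. A vector $h$ defines a directed graph as follows: keep $e$ if $\ell_eh>0$, reverse it if $\ell_eh<0$, and delete it otherwise.

\begin{lemma}\label{lem:lin}
Suppose this directed graph has no cycle, for any $h$. Suppose the maps $A(w)=\sum_{e\in E}y_e(w)\,b_e\ell_e$, with $y_e(w)\geq0$, satisfy Assumption~\ref{ass:rank}. Then there are an invertible map $B:\RR^n\to H$ and numbers $c_e>0$ such that $\ell_e=c_e\,b_e\tr B$ for all $e\in E$.
\end{lemma}

\subsubsection*{Proof of Lemma~\ref{lem:lin}}
The forms on any undirected cycle are linearly dependent. Otherwise we could give them arbitrary signs and create a directed cycle. Since $A$ is invertible, the forms span the dual of $\RR^n$. Choose a basis $(\ell_f)_{f\in T}$. The $n$ edges of $T$ contain no cycle, so $T$ is a spanning tree and $(b_f)_{f\in T}$ is a basis of $H$. For $e\notin T$, write
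\[
\ell_e=\sum_{f\in T}m_{ef}\ell_f,\qquad b_e=\sum_{f\in T}\beta_{ef}b_f.
\]
The matrix $\beta$ is a network matrix, so all its minors are $0$ or $\pm1$. We record two properties.

First, if a minor $\det\beta_{IJ}$ is zero, so is $\det m_{IJ}$. Indeed, the $n$ edges of $(T\setminus J)\cup I$ then contain a cycle, so their forms are dependent. In particular, $\beta_{ef}=0$ implies $m_{ef}=0$.

Second, $m_{ef}\beta_{ef}\geq0$. Suppose not. Choose $h$ with $\ell_fh=-\beta_{ef}$, and $\ell_{f'}h=-\varepsilon\beta_{ef'}$ for the other edges $f'$ of $T$. For small $\varepsilon>0$, we get $\ell_eh>0$. Then $e$ and the path in $T$ between its ends form a directed cycle, a contradiction.

Where $\beta_{ef}\neq0$, put $\rho_{ef}:=m_{ef}/\beta_{ef}\geq0$. Define a directed graph $\Gamma$ whose vertices are the elements of $E$. For $e\notin T$ and $f\in T$, it has an arc $e\to f$ if $\beta_{ef}\neq0$, and an arc $f\to e$ if $m_{ef}\neq0$.

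\emph{The graph $\Gamma$ is strongly connected.} Otherwise, there is a nonempty proper subset $F\subset E$ that no arc leaves. Every $e\notin T$ has an arc to $T$ and an arc from $T$, so $F\cap T$ is neither empty nor equal to $T$. Let
\[
X:=\{h:\ell_fh=0\text{ for all }f\in T\setminus F\},\qquad X':=\operatorname{span}\{b_f:f\in T\cap F\}.
\]
Both have dimension $|T\cap F|$. If $e\notin F$, then $\ell_e$ vanishes on $X$. If $e\in F$, then $b_e\in X'$. Hence $A(w)X\subseteq X'$ for every $w$, and $AX=X'$. So $X$ is invariant under all $A^{-1}A(w)$, which contradicts Assumption~\ref{ass:rank}.

\emph{On a simple directed cycle of $\Gamma$, the product of $\rho$ over arcs entering $T$ equals the product over arcs leaving $T$.} The second product is positive by the definition of $\Gamma$. We argue by induction on the length, the case of length two being trivial.

Suppose the cycle has a chord, that is, nonconsecutive vertices $e\notin T$ and $f\in T$ with $\beta_{ef}\neq0$. The arc $e\to f$ and the part of the cycle from $f$ to $e$ form a shorter directed cycle. By induction, $\rho_{ef}>0$. So $f\to e$ is also an arc, and it forms a shorter directed cycle with the remaining part. Multiplying the two identities and cancelling $\rho_{ef}$ gives the claim.

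Suppose there is no chord, and let $I$ and $J$ be the sets of vertices of the cycle outside and inside $T$. The expansion of $\det\beta_{IJ}$ has exactly two nonzero terms, each equal to $\pm1$. Since the minor cannot be $\pm2$, they cancel. Hence $\det m_{IJ}=0$. Up to sign, this determinant is the difference between the two products.

By strong connectivity, every arc lies on a directed cycle. So $\rho_{ef}>0$ whenever $\beta_{ef}\neq0$, and every arc can be reversed. The identity on cycles then yields positive numbers $(c_e)_{e\in E}$ with $\rho_{ef}=c_e/c_f$. Define $B$ by $b_f\tr B=\ell_f/c_f$ for $f\in T$. It is invertible, and for $e\notin T$,
\[
\ell_e=\sum_{f\in T}\beta_{ef}\frac{c_e}{c_f}\ell_f=c_e\,b_e\tr B.\qed
\]

\subsection{Flows and marginal effects}

\subsubsection*{Proof of Theorem~\ref{thm:id}}
Let $\theta_{jk}(w)$ and $\theta^g_{jk}(w)$ be the two derivatives in Assumption~\ref{ass:smooth}. Since $1\{D(z+h)=j\}-1\{D(z)=j\}=\sum_{k\neq j}\xi_{jk}(h)$, Assumption~\ref{ass:exo} gives
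\begin{equation}\label{eq:acc}
A_j(w)=\sum_{k\neq j}\theta_{jk}(w),\qquad A_j^g(w)=\sum_{k\neq j}\theta^g_{jk}(w).
\end{equation}

Fix a pair of sectors, and consider the linear forms $\theta_{jk}(w)$, $\theta^g_{jk}(w)$ and $-\theta^g_{kj}(w)$, for all $w$. If one of them is positive at $h$, there is a flow from $k$ to $j$ between $z$ and $z+th$ for all small $t>0$. If one is negative, there is a flow from $j$ to $k$. By Assumption~\ref{ass:mon}, no two of these forms take opposite signs at the same $h$. The nonzero ones are therefore positive multiples of a single form. Let $E$ be the set of pairs for which some form is nonzero, and call that form $\ell_e$.

By Assumption~\ref{ass:mon} and (\ref{eq:acc}), Lemma~\ref{lem:lin} applies. It gives an invertible $B$ such that
\begin{equation}\label{eq:theta}
\theta_{jk}(w)=\lambda_{jk}(w)(e_j-e_k)\tr B,\qquad\theta^g_{jk}(w)=\mu_{jk}(w)(e_j-e_k)\tr B,
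\end{equation}
with $\lambda_{jk}(w)=\lambda_{kj}(w)\geq0$ and $\mu_{jk}(w)\geq0$. Thus (\ref{eq:fact}) holds. The matrices $Q(w):=B\tr A(w)=B\tr\Lambda(w)B$ are symmetric and positive semidefinite. Their average $Q=B\tr A$ is invertible, hence positive definite. Rescale $B$ so that $Q$ has trace one.

Any other solution of the symmetry equations can be written $BR$, with $R$ an $n\times n$ matrix. It satisfies $R\tr Q(w)=Q(w)R$ for all $w$, and so $R\tr Q=QR$. Therefore $R$ commutes with $Q^{-1}Q(w)=A^{-1}A(w)$. Being self-adjoint for the inner product $Q$, the matrix $R$ has a real eigenvalue. The corresponding eigenspace is invariant under every $A^{-1}A(w)$, so it is $\RR^n$ by Assumption~\ref{ass:rank}. This proves (1).

For $j\neq k$, we have $(e_j-e_l)\tr Bh^k=-1\{l=k\}$. By (\ref{eq:acc}) and (\ref{eq:theta}),
\[
A_j(w)h^k=-\lambda_{jk}(w),\qquad A_j^g(w)h^k=-\mu_{jk}(w).
\]
At most one of the two events in $\xi_{jk}(h)$ has positive probability. Hence the probability of a switch from $k$ to $j$ is the positive part of $\EE[\xi_{jk}(h)\mid W=w]$, which proves (2). In the same way, the integrals of $g(Y_j)$ and $g(Y_k)$ over that event, given $W=w$, equal $\mu_{jk}(w)$ and $\mu_{kj}(w)$ times $[(Bh)_j-(Bh)_k]_+$, up to $o(|h|)$. Dividing by the probability gives (3).\qed

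\subsubsection*{Proof of Proposition~\ref{prop:non}}
Let $\cZ$ be a small ball around the origin of $H\cong\RR^2$. For $r\in\{1/2,2\}$, let $\lambda_{01}=\lambda_{02}=1$ and $\lambda_{12}=r$. Define $\Lambda$ as in (\ref{eq:fact}), and $v(z)\in H$ by $\Lambda v(z)=z$.

For each pair $j<k$, a mass $\lambda_{jk}/6$ of individuals choose $j$ if $v_j(z)-v_k(z)>T$, and $k$ otherwise, where $T$ is uniform on $[-1/12,1/12]$. For each $j$, a mass $1/3-\sum_{k\neq j}\lambda_{jk}/12$ always choose $j$. Selection is monotone, and $p_j(z)=1/3+z_j$.

Outcomes are independent of $T$ within each of these groups. Both $Y_1$ and $Y_2$ equal one with probability $1/2$. The probability that $Y_0=1$ is $1/2+(r-1)/10$ in group $\{0,1\}$, $1/2-(r+2)/10$ in group $\{0,2\}$, and $13/20$ among those who always choose $0$. Since $z_2-z_0=(r-1)(v_0-v_1)-(r+2)(v_0-v_2)$, we obtain
\[
\PP(Y=1,D=j\mid Z=z)=\tfrac12p_j(z)+\tfrac1{10}(z_2-z_0)1\{j=0\}.
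\]
The distribution of observables does not depend on $r$, and all flows are smooth. The marginal effect of sector $0$ relative to sector $1$ is $(r-1)/10$, which is $-1/20$ or $1/10$.\qed

\subsection{Roy selection}

\subsubsection*{Proof of Theorem~\ref{thm:test}}
By (\ref{eq:up}) and Theorem~\ref{thm:id}(2), the gradient of $v_j-v_k$ is a positive multiple of $(e_j-e_k)\tr B$, for each pair. These gradients add up along triples of sectors, so the multiples are equal. If $\tilde v$ is the index of another model that satisfies the assumptions and generates the same data, the Jacobian of $\tilde v\circ v^{-1}$ is therefore a positive scalar matrix at every point. Since $n\geq2$, the scalar is constant. This identifies $v$ as claimed.

\emph{Necessity.} Since $U$ has full support, (\ref{eq:iff}) holds on $\cZ$. Under Definition~\ref{def:earn}, $-c$ satisfies (\ref{eq:up}). By Step 4 in the proof of Theorem~\ref{thm:rep}, $c=a-\kappa v$, up to a term common to all sectors. In particular, cost differences are continuous. The event of a switch from $k$ to $j$ between $z$ and $z'$ belongs to $\cI$, up to null sets. On that event,
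\[
c_j(z')-c_k(z')<\EE[Y_j-Y_k\mid\cI]<c_j(z)-c_k(z).
\]
Averaging over the event and applying Theorem~\ref{thm:id}(3) gives (\ref{eq:I}). Under perfect foresight, $Y_j-Y_k$ itself lies in this shrinking interval, which gives (\ref{eq:P}).

\emph{Sufficiency.} Fix $j\neq k$ and let $\sigma:=U_j-U_k$. Under (\ref{eq:I}) and (\ref{eq:P}) respectively, define
\[
\zeta:=Y_j-Y_k-\kappa\sigma-a_j+a_k\qquad\text{and}\qquad\zeta:=e^{i\omega Y_j}-e^{i\omega(Y_k+\kappa\sigma+a_j-a_k)}.
\]
Fix numbers $t_l$ for $l\neq j,k$, and let $O:=\{U_l-U_k<t_l\text{ for all }l\neq j,k\}$. Let $z(s)$ be the instrument value at which $v_k-v_j=s$ and $v_k-v_l=t_l$. It is differentiable in $s$, and $c_j-c_k=\kappa s+a_j-a_k$ at $z(s)$.

For $s'<s$, those who switch from $k$ to $j$ between $z(s)$ and $z(s')$ are, up to a null set, the individuals in $O\cap\{s'<\sigma\leq s\}$. Write the integral of $\zeta$ over this event as $\Psi(s)-\Psi(s')$. As either endpoint tends to the other, the probability of the event is $O(s-s')$, by Theorem~\ref{thm:id}(2). The mean of $\zeta$ on it tends to zero, by Theorem~\ref{thm:id}(3) and (\ref{eq:I}) or (\ref{eq:P}). So $\Psi$ has derivative zero everywhere, and is constant. The events $O\cap\{s'<\sigma\leq s\}$ form a $\pi$-system that generates the $\sigma$-algebra of $U$, and $\zeta$ is integrable on each strip $\{s'<\sigma\leq s\}$. Hence $\EE[\zeta\mid U]=0$.

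Under (\ref{eq:I}), this gives $\EE[Y_j-Y_k\mid U]=\kappa(U_j-U_k)+a_j-a_k$. Let $\cI$ be generated by $U$. Then $\EE[Y_k\mid\cI]-c_k(z)$ equals $\kappa(v_k(z)+U_k)$, up to a term common to all sectors. This proves (1).

Under (\ref{eq:P}), take $k=0$ and let $\tilde Y_j:=Y_0+\kappa(U_j-U_0)+a_j-a_0$. We have shown that $(\tilde Y_j,U)$ and $(Y_j,U)$ have the same distribution, for each $j$. The distribution of observables depends on potential outcomes only through these pairs, so replacing $Y_j$ by $\tilde Y_j$ does not change it. Choices maximize $\tilde Y_j-c_j(z)$, which proves (2).

Finally, under perfect foresight, (\ref{eq:I}) identifies the cost differences, and
\[
\PP(Y\leq y,D=0\mid Z=z)=\PP\big(Y_0\leq y,\ Y_j-Y_0\leq c_j(z)-c_0(z)\text{ for all }j\geq1\big).
\]
The vector of cost differences ranges over $\RR^n$. This identifies the distribution of $(Y_0,Y_1-Y_0,\dots,Y_n-Y_0)$, and proves (3).\qed

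\end{appendix}

\end{document}
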